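\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\NC}{\mathbf{NC}}
\newcommand{\TC}{\mathbf{TC}}
\newcommand{\NP}{\mathbf{NP}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}

\title{Strongly exponential monotone lower bounds\\ for Boolean functions of small depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor in the exponent, how much negations can save in a Boolean circuit.
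\begin{enumerate}
\item We give an explicit monotone function of $n$ variables that is in uniform $\NC^2$ and needs monotone circuits of size $2^{\Omega(n)}$. The function is the full-rank function of a binary matrix. For such functions Cavalar, Fabris, Mukhopadhyay, Srinivasan and Yehudayoff (2025) proved the bound $2^{n^{1/3-o(1)}}$. The best previous bound for any explicit function was $2^{\Omega(\sqrt n)}$.
\item We give a monotone function that has majority circuits of constant depth and polynomial size, and needs monotone circuits of size $2^{\Omega(n/\log n)}$. This answers a question of the same authors.
\end{enumerate}
Both results follow from one criterion: a monotone circuit that accepts sparse random partial words and rejects a $t$-wise uniform distribution on full words has size $2^{\Omega(t)}$. In place of sunflowers, the proof uses a subadditive measure on rectangles. An entropy argument shows that, when this measure is small, it can be halved by discarding exponentially small sets of inputs.
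\end{abstract}

\section{Introduction}

\subsection{Background and results}

\paragraph{Strongly exponential separation.}
Razborov~\cite{Raz85} introduced the approximation method and proved the first superpolynomial lower bounds for monotone Boolean circuits. Bounds of the form $2^{n^{\varepsilon}}$ followed soon after~\cite{And85,AB87}. The exponent then rose slowly. It stood near $n^{1/3}$ for a long time (see~\cite{HR00}), until Cavalar, Kumar and Rossman~\cite{CKR22} reached $2^{n^{1/2-o(1)}}$ for a function in $\NP$.

Tardos~\cite{Tar88} showed that exponential bounds hold even for functions in $\mathbf P$, and G\"o\"os, Kamath, Robere and Sokolov~\cite{GKRS19} showed this for $\NC^2$. The bound $2^{n^{1/3-o(1)}}$ was obtained for $\mathbf P$ by de Rezende and Vinyals~\cite{dRV25}, and for $\NC^2$ by Cavalar, Fabris, Mukhopadhyay, Srinivasan and Yehudayoff~\cite{CFMSY25}. More recently, Rao~\cite{Rao26} proved the bound $2^{\Omega(\sqrt v)}$ for bipartite matching on $v$ vertices, and a preprint of Sheshadri~\cite{She26} gives $2^{\Omega(\sqrt n)}$ for a function in $\NC^2$. As far as we know, the latter is the largest bound to date for any explicit function.

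Bounds of the form $2^{\Omega(n)}$ are known for monotone formulas~\cite{PR17}. They are also known for monotone arithmetic circuits, even for a polynomial with small depth-three circuits~\cite{CFMSY25}. For monotone Boolean circuits, such a bound has been a long-standing problem even for functions in $\NP$ (see~\cite{CFMSY26}). Our first theorem solves it.

We use the functions of~\cite{CFMSY25}. For a matrix $M\in\F^{k\times n}$, the function $f_M:\{0,1\}^n\to\{0,1\}$ reads its input as a set of columns of $M$, and accepts if these columns span $\F^k$. As in~\cite{CFMSY25}, circuits are \emph{uniform} if they can be constructed in polynomial time.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, one can construct in time $\mathrm{poly}(n)$ a matrix $M$ over $\F_2$ with $n$ columns and the following properties:
\begin{enumerate}
\item $f_M$ has uniform Boolean circuits of polynomial size and depth $O(\log^2 n)$.
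\item Every monotone Boolean circuit for $f_M$ has size $2^{\Omega(n)}$.
\end{enumerate}
\end{theorem}

Every monotone function has a monotone DNF with at most $n2^n$ gates, so the theorem is optimal up to the constant in the exponent.

The min-terms of $f_M$ are the bases of a matroid. Theorem~\ref{thm:main} therefore also gives a strongly exponential gap between the greedy algorithm and pure dynamic programming, in the sense of Jukna and Seiwert~\cite{JS20}. It also gives an explicit multilinear polynomial all of whose powers need monotone arithmetic circuits of size $2^{\Omega(n)}$. See Corollary~\ref{cor:matroid}.

\paragraph{Constant-depth separation.}
Some monotone functions with small constant-depth circuits need monotone circuits of superpolynomial size~\cite{CGRSS25}. The authors of~\cite{CFMSY25} asked whether the gap can be exponential for some constant-depth model, and noted that this was open even for depth $O(\log n)$. We show that it can be almost strongly exponential.

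\begin{theorem}\label{thm:tc}
For all sufficiently large $n$, there is a monotone function $g:\{0,1\}^n\to\{0,1\}$ with the following properties:
\begin{enumerate}
\item $g$ has uniform circuits of polynomial size and constant depth, built from majority and negation gates. That is, $g$ is in $\TC^0\subseteq\NC^1$.
\item Every monotone Boolean circuit for $g$ has size $2^{\Omega(n/\log n)}$.
\end{enumerate}
\end{theorem}

They also asked whether a function of the form $f_M$ can give an exponential separation in constant depth. Remark~\ref{rem:rank} shows that it can.

\subsection{Challenges and proof ideas}

\paragraph{The square-root obstacle.}
To prove a bound of $2^w$, the approximation method can afford an error of about $2^{-w}$ per gate. Sunflower arguments approximate each gate by a DNF. At this accuracy, an OR of many fewer than $w$ variables cannot be replaced by the constant $1$. The accepted inputs are therefore chosen to have density below about $1/w$, so that they usually miss such an OR. They must also contain at least $w$ ones, and this forces $n\gtrsim w^2$. To get $w=\Omega(n)$ we need inputs of constant density, and we give up DNF approximators.

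We do keep the hard distributions of~\cite{CFMSY25}. The accepted inputs are sparse and truly random. The rejected inputs are denser, but come from a code and are only $t$-wise independent. It is convenient to view the former as random partial words $a$, and the latter as full words $x$.

\paragraph{A measure on rectangles.}
As usual, we associate with each gate the set $A$ of partial words that it accepts and the set $B$ of full words that it rejects. By monotonicity, no word in $B$ extends a partial word in $A$. This fact alone is useless, since it also holds at the output gate. We consider a low-degree version of it. We take the probability that a random erasure of a word lands in $A$, truncate this function to degree $d=\Theta(t)$, and measure its size on $B$. This leads to a quantity $N(A,B)$ that we call the \emph{overlap}.

The overlap is $2^{-\Omega(t)}$ at the inputs and $\Omega(1)$ at the output, and it is subadditive. This gives a lower bound for formulas, just as Razborov's rank measure does~\cite{Raz90,PR17}. In a circuit, however, the overlap could double at every gate. Our main lemma undoes the doubling by removing sets of probability $2^{-\Omega(t)}$ from $A$ and $B$. These losses add up over the gates of the circuit rather than over its paths.

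\paragraph{Why the overlap can be reduced.}
Suppose first that $a$ is a random erasure of a truly random, denser partial word $y$. Suppose that each $a\in A$ extends into a set $Y$ with probability at most $\tau$, and that each $y\in Y$ erases into $A$ with probability at most $\tau$. The obvious bound on $\Pr[a\in A,\,y\in Y]$ is $\tau$. Now insert a partial word $z$ between $a$ and $y$. Given $z$, the two events are independent, so
\[
\Pr[a\in A,\,y\in Y]=\E_z\bigl[\Pr[a\in A\mid z]\cdot\Pr[y\in Y\mid z]\bigr].
\]
For the $z$ that matter, \emph{each} factor is not much larger than $\tau$. For the first factor this comes from hypercontractivity, and for the second from Shearer's inequality. The product is then $\tau^{1+\Omega(1)}$, which more than pays for the doubling.

The set $B$ lives in the code, where Shearer's inequality is not available. So we first replace $B$ by a function of a truly random $y$ that has the same low-degree moments. This function may take negative values, and we show that its absolute value is good enough.

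\paragraph{Related ideas.}
Discarding a few inputs at each gate is the idea of the approximation method~\cite{Raz85}. A version for rectangles appears in~\cite{GGKS20}. Truncating a density to low degree is familiar from pseudo-calibration~\cite{BHKKMP19}. Our main lemma is similar in spirit to the edge-removal lemma of Friedgut and Regev for product graphs~\cite{FR18}, although we need polynomial bounds and use a different proof.

\subsection{Open problems}

\paragraph{The logarithm in constant depth.}
We do not know whether a monotone function in $\TC^0$, or in $\NC^1$, can need monotone circuits of size $2^{\Omega(n)}$. A different function would be required, because Theorem~\ref{thm:tc} is tight for ours (Remark~\ref{rem:tight}).

\paragraph{Real matrices.}
For a real matrix $M$, a lower bound for $f_M$ applies to all powers of a polynomial in $\mathbf{VP}$~\cite{CFMSY25,CFMSY26}. The rejected inputs used in those works are not exactly $t$-wise independent, and our criterion does not apply to them. Is there a real matrix for which the bound $2^{\Omega(n)}$ holds?

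\paragraph{The constant.}
The constant in the exponent of Theorem~\ref{thm:main} is very small, and we have not optimized it. Does some explicit function need monotone circuits of size $2^{(1-o(1))n}$?

\paragraph{Organization of the paper.}
Section~\ref{sec:criterion} proves the lower bound criterion. Theorem~\ref{thm:main} is derived from it in Section~\ref{sec:rank}, and Theorem~\ref{thm:tc} in Section~\ref{sec:tc}.

\section{A lower bound criterion from bounded independence}\label{sec:criterion}

Let $\Sigma$ be a finite alphabet and let $\Sigma_*=\Sigma\cup\{*\}$, where $*$ marks an erased position. Elements of $\Sigma_*^m$ are \emph{partial words}.

\begin{definition}[Distributions]
In the distribution $U_q$ on $\Sigma_*^m$, each coordinate is independently a uniform element of $\Sigma$ with probability $q$, and is $*$ otherwise. A distribution $D$ on $\Sigma^m$ is \emph{$t$-wise uniform} if its restriction to any set of at most $t$ coordinates is uniform.
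\end{definition}

\begin{definition}[Circuits over tests]
A \emph{test} is a Boolean function on $\Sigma_*^m$ of the form $w\mapsto[w_i\in S]$, where $i\in[m]$ and $S\subseteq\Sigma$. In particular, a test is false if its position is erased. A \emph{monotone circuit over tests} has tests and constants as inputs, and $\wedge$ and $\vee$ gates of fan-in two. Its size is the number of these gates.
\end{definition}

\begin{theorem}[Lower bound criterion]\label{thm:criterion}
There are absolute constants $q\in(0,1)$ and $L\ge1$ such that the following holds for all $\Sigma$, $m$ and $t\ge L$. Let $D$ be a $t$-wise uniform distribution on $\Sigma^m$, and let $\Phi$ be a monotone circuit over tests with
\[
\Pr_{a\sim U_q}[\Phi(a)=1]\ge\tfrac12
\qquad\text{and}\qquad
\Pr_{x\sim D}[\Phi(x)=0]\ge\tfrac12 .
\]
Then $\Phi$ has size at least $2^{t/L}$.
\end{theorem}

The proof occupies the rest of this section. Fix $\Sigma$, $m$, $t$ and $D$.

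\subsection{Erasures and low-degree functions}

Let $0<q<p<r<1$ be constants, chosen below. Given a word $x\in\Sigma^m$, draw $\xi_1,\dots,\xi_m$ uniformly from $[0,1]$, independently of each other and of $x$. Define three partial words by
\[
y_i=\begin{cases}x_i&\xi_i\le r\\ *&\text{otherwise,}\end{cases}\qquad
z_i=\begin{cases}x_i&\xi_i\le p\\ *&\text{otherwise,}\end{cases}\qquad
a_i=\begin{cases}x_i&\xi_i\le q\\ *&\text{otherwise.}\end{cases}
\]
Then $x\to y\to z\to a$ is a Markov chain in which each step erases more positions. We use three kinds of expectation:
\begin{itemize}
\item $\E$, $\Pr$ and the norms $\|\cdot\|_s$ refer to a uniformly random $x$. In this case $a\sim U_q$.
\item $\E_D$ refers to $x\sim D$.
\item $\E_\xi$ is the expectation over $\xi$ alone, with $x$ fixed.
\end{itemize}

For uniform $x$, the tuples $(x_i,y_i,z_i,a_i)$, $i\in[m]$, are independent and identically distributed. So every real function $F$ of them has an orthogonal (Efron--Stein) decomposition $F=\sum_{V\subseteq[m]}F^{=V}$; see~\cite[Section~8.3]{OD14}. Here $F^{=V}$ depends only on the coordinates in $V$ and has mean zero in each of them. If $F$ is a function of just one of the four words, then so is each $F^{=V}$. We write $F^{\le j}=\sum_{|V|\le j}F^{=V}$, and define $F^{>j}$ and $F^{\ge j}$ similarly.

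A function has \emph{degree at most $j$} if $F=F^{\le j}$. Equivalently, it is a sum of functions of at most $j$ coordinates each. The degree of a product is at most the sum of the degrees. The only property of $D$ that we use is
\begin{equation}\label{eq:moments}
\E_D[R]=\E[R]\qquad\text{whenever $R$ has degree at most $t$.}
\end{equation}

We need three known inequalities. It is important that the constant in the first one does not depend on the product space.

\begin{fact}[Bourgain~\cite{Bou80}; see {\cite[Theorem~10.39]{OD14}}]\label{fact:proj}
There is an absolute constant $K\ge2$ such that every function $F$ of finitely many i.i.d.\ finite-valued random variables with $|F|\le1$ satisfies $\|F^{\le j}\|_{16}\le K^j$ and $\|F^{>j}\|_{16}\le K^j$ for all $j\ge1$.
\end{fact}

The cited theorem is the first bound. The second follows from the triangle inequality after enlarging $K$.

\begin{fact}[Hypercontractivity; see {\cite[Theorem~10.21]{OD14}}]\label{fact:hyper}
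For every $p\in(0,1)$ there is $\Lambda=\Lambda(p)\ge4$ such that every polynomial $P$ of degree at most $d$ in independent $p$-biased bits satisfies $\|P\|_8\le\Lambda^d\|P\|_2$.
\end{fact}

\begin{fact}[Shearer's inequality~\cite{CGFS86}]\label{fact:shearer}
Let $\mu$ be a product distribution on a finite product set, and let $\nu$ be a distribution on the support of $\mu$. Let $J$ contain each coordinate independently with probability $\lambda$. Then the marginals on $J$ satisfy $\E_J\KL(\nu_J\,\|\,\mu_J)\le\lambda\KL(\nu\,\|\,\mu)$.
\end{fact}

Here $\KL(\nu\,\|\,\mu)=\E_\nu\log(\nu/\mu)\ge0$ is the relative entropy. This form follows from the usual form $\E_J H(\nu_J)\ge\lambda H(\nu)$, because $\log\mu$ is a sum over the coordinates.

We also use that erasing damps high degrees.

\begin{lemma}\label{lem:decay}
Let $j\ge0$.
\begin{enumerate}
\item If $f$ is a function of $a$ and $F=\E[f\mid z]$, then $\|F^{\ge j}\|_2\le(q/p)^{j/2}\|f\|_2$.
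\item If $\Gamma$ is a function of $x$ and $G=\E[\Gamma\mid y]$, then $\|G^{\ge j}\|_2\le r^{j/2}\|\Gamma\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one coordinate of two words in the chain, kept with probabilities $u<v$, and put $\theta=u/v$. Let $T$ map a function $f$ of the sparser coordinate to its conditional expectation given the denser one. We claim that $\Var(Tf)\le\theta\Var(f)$. Subtracting a constant, we may assume $f(*)=0$, and then $Tf=\theta f$ pointwise. If $m_1,m_2$ are the first two moments of $f$ on a uniform symbol, then
\[
\Var(Tf)=\theta^2(vm_2-v^2m_1^2)=\theta(um_2-uvm_1^2)\le\theta(um_2-u^2m_1^2)=\theta\Var(f).
\]
So $T$ fixes constants, and maps mean-zero functions to mean-zero functions with norm at most $\sqrt\theta$. The same holds for its adjoint, which is the conditional expectation in the other direction. Their tensor powers therefore map $V$-components to $V$-components with norm at most $\theta^{|V|/2}$. Take $(u,v)=(q,p)$ for item~1 and $(u,v)=(r,1)$ for item~2.
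\end{proof}

\paragraph{Choice of parameters.}
With $K$ from Fact~\ref{fact:proj} and $\Lambda(\cdot)$ from Fact~\ref{fact:hyper}, define in this order
\[
r=(2K)^{-2},\qquad p=r/6,\qquad \Lambda=\Lambda(p),\qquad \rho=(K\Lambda^{40})^{-7},\qquad q=\rho^2p .
\]
Let $L_0\ge4$ be an integer with $2^{-L_0}(2K^2)^4\le\Lambda^{-148}$, and let $L=4L_0+16$. All of these are absolute constants. For $t\ge L$, put
\[
d=\lfloor 2t/L\rfloor,\qquad k=L_0d,\qquad \gamma=\Lambda^{-d}.
\]
Then $d\ge\max\{2,t/L\}$, $k+4d\le t/2$ and $\gamma\le1/4$.

\subsection{The overlap of a rectangle}

For $A\subseteq\Sigma_*^m$, define two functions of $z$:
\[
F_A=\Pr[a\in A\mid z]\qquad\text{and}\qquad P_A=F_A^{\le d}.
\]
They are very close. By H\"older's inequality, Lemma~\ref{lem:decay} and Fact~\ref{fact:proj},
\begin{equation}\label{eq:trunc}
\|F_A-P_A\|_8\le\|F_A^{>d}\|_2^{1/7}\,\|F_A^{>d}\|_{16}^{6/7}\le(\rho^{1/7}K)^d=\gamma^{40}.
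\end{equation}
This is a statement about uniform $x$. The two functions need not be close when $x\sim D$.

\begin{definition}[Overlap]
For $A\subseteq\Sigma_*^m$ and $B\subseteq\Sigma^m$, let
\[
N(A,B)=\max_{A_0\subseteq A}\ \E_D\bigl[\one_B(x)\,P_{A_0}(z)^2\bigr]^{1/2}.
\]
\end{definition}

\begin{lemma}\label{lem:basic}
The overlap has the following properties.
\begin{enumerate}
\item Both $N(A_1\cup A_2,B_1\cap B_2)$ and $N(A_1\cap A_2,B_1\cup B_2)$ are at most $N(A_1,B_1)+N(A_2,B_2)$.
\item If a test or a constant is true on all of $A$ and false on all of $B$, then $N(A,B)\le\gamma^{39}$.
\item If $U_q(A)\ge1/4$ and $D(B)\ge1/4$, then $N(A,B)\ge1/16$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The overlap is increasing in both arguments. It is subadditive in $B$ because $\one_{B_1\cup B_2}\le\one_{B_1}+\one_{B_2}$. Every $A_0\subseteq A_1\cup A_2$ is a disjoint union of sets $A_1'\subseteq A_1$ and $A_2'\subseteq A_2$, and then $P_{A_0}=P_{A_1'}+P_{A_2'}$. So the triangle inequality gives subadditivity in $A$. Both bounds follow.

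(2) For a constant, one of the two sets is empty and the overlap is $0$. Consider a test $[w_i\in S]$. Let $A_0\subseteq A$ and $F=F_{A_0}$. Since $a$ is an erasure of $z$, we have $F(z)=0$ whenever $z_i\notin S$. Let
\[
R=\sum_{V:\ |V\setminus\{i\}|\le d-1}F^{=V}.
\]
For each fixed value of $z_i$, this is the truncation of $F$ to degree $d-1$ as a function of the other coordinates. Hence $R(z)=0$ whenever $z_i\notin S$, and in particular whenever $x\in B$. The difference $P_{A_0}-R$ is the sum of the components $F^{=V}$ with $|V|=d$ and $i\notin V$. By~\eqref{eq:moments} and Lemma~\ref{lem:decay},
\[
\E_D[\one_BP_{A_0}^2]\le\E_D[(P_{A_0}-R)^2]=\|P_{A_0}-R\|_2^2\le\rho^{2d}\le\gamma^{78}.
\]

(3) Let $\alpha=U_q(A)$, which is the constant term of $P_A$. By~\eqref{eq:moments} and Lemma~\ref{lem:decay}, we have $\E_D[(P_A-\alpha)^2]=\|P_A-\alpha\|_2^2\le\rho^2$. So $N(A,B)\ge\alpha\sqrt{D(B)}-\rho\ge1/8-\rho\ge1/16$.
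\end{proof}

Our main lemma removes the factor of two that item~1 loses.

\begin{lemma}[Pruning lemma]\label{lem:prune}
If $N(A,B)\le2\gamma^{39}$, then there are $A'\subseteq A$ and $B'\subseteq B$ with
\[
U_q(A\setminus A')\le\gamma,\qquad D(B\setminus B')\le\gamma,\qquad N(A',B')\le\gamma^{39}.
\]
\end{lemma}

We first derive the criterion from it.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Going through $\Phi$ in topological order, we assign to each node $g$ a pair $(A_g,B_g)$ with $N(A_g,B_g)\le\gamma^{39}$. For an input $g$, take $A_g=\{a\in\Sigma_*^m:g(a)=1\}$ and $B_g=\{x\in\Sigma^m:g(x)=0\}$, and use Lemma~\ref{lem:basic}(2). For a gate, put
\[
(A,B)=\begin{cases}
(A_{g_1}\cup A_{g_2},\ B_{g_1}\cap B_{g_2})&\text{if }g=g_1\vee g_2,\\
(A_{g_1}\cap A_{g_2},\ B_{g_1}\cup B_{g_2})&\text{if }g=g_1\wedge g_2.
\end{cases}
\]
By Lemma~\ref{lem:basic}(1), $N(A,B)\le2\gamma^{39}$. Let $(A_g,B_g)$ be the pair $(A',B')$ given by Lemma~\ref{lem:prune}.

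Let $E_1$ be the union of the sets $A\setminus A'$ over all gates, and let $E_0$ be the union of the sets $B\setminus B'$. By induction on $g$, the set $A_g$ contains every $a\notin E_1$ with $g(a)=1$, and $B_g$ contains every $x\notin E_0$ with $g(x)=0$.

Suppose that $\Phi$ has at most $1/(4\gamma)$ gates. Then $U_q(E_1)\le1/4$ and $D(E_0)\le1/4$. So the output node $g$ has $U_q(A_g)\ge1/4$ and $D(B_g)\ge1/4$. Lemma~\ref{lem:basic}(3) gives $1/16\le\gamma^{39}$, which is false. Hence the size of $\Phi$ exceeds $1/(4\gamma)\ge4^{d-1}\ge2^d\ge2^{t/L}$.
\end{proof}

\subsection{Proof of the pruning lemma}

The proof has two steps. The first replaces a set of words under $D$ by a nonnegative weight function of a truly random $y$.

\begin{claim}[Transfer]\label{claim:transfer}
Let $A\subseteq\Sigma_*^m$ and $B\subseteq\Sigma^m$, and suppose that $\E_\xi[P_A^2]\le\gamma^{76}$ for every $x\in B$. Then there is a function $h(y)\ge0$ with $\|h\|_2\le1$ such that:
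\begin{enumerate}
\item $\E_D[\one_BP^2]\le\E[hP^2]$ for every function $P(z)$ of degree at most $d$.
\item $\E[hF_A^4]\le\gamma^{144}$.
\end{enumerate}
\end{claim}

The second step does not involve $D$. Its hypothesis gives $\E[hF_A^2]\le\tau^2$ by Cauchy--Schwarz. The point is that, after pruning $A$, the exponent is strictly larger than $2$.

\begin{claim}[Entropy gain]\label{claim:gain}
Let $0<\tau\le1$ and $A\subseteq\Sigma_*^m$. Let $h(y)\ge0$ satisfy $\|h\|_2\le1$ and $\E[hF_A^4]\le\tau^4$. Then there is $A'\subseteq A$ with
\[
U_q(A\setminus A')\le\tau^{1/5}\qquad\text{and}\qquad\E[hF_{A'}^2]\le\tau^{20/9}.
\]
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Let $B'=\{x\in B:\E_\xi[P_A^2]\le\gamma^{76}\}$. Since $\E_D[\one_BP_A^2]\le4\gamma^{78}$, Markov's inequality gives $D(B\setminus B')\le4\gamma^2\le\gamma$. Apply Claim~\ref{claim:transfer} to $A$ and $B'$ to get $h$. Then apply Claim~\ref{claim:gain} with $\tau=\gamma^{36}$ to get $A'$. We have $U_q(A\setminus A')\le\gamma$ and $\E[hF_{A'}^2]\le\gamma^{80}$.

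Let $A_0\subseteq A'$, so that $0\le F_{A_0}\le F_{A'}$. By Claim~\ref{claim:transfer}(1), the triangle inequality, Cauchy--Schwarz and~\eqref{eq:trunc},
\begin{align*}
\E_D[\one_{B'}P_{A_0}^2]^{1/2}\le\E[hP_{A_0}^2]^{1/2}
&\le\E[hF_{A_0}^2]^{1/2}+\E[h(F_{A_0}-P_{A_0})^2]^{1/2}\\
&\le\E[hF_{A'}^2]^{1/2}+\|F_{A_0}-P_{A_0}\|_4
\le2\gamma^{40}\le\gamma^{39}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:transfer}]
Consider the linear functional $R\mapsto\E_D[\one_BR]$ on the functions $R(x)$ of degree at most $t/2$. By~\eqref{eq:moments}, its absolute value is at most $\E_D[R^2]^{1/2}=\|R\|_2$. So it equals $R\mapsto\E[\Gamma R]$ for some function $\Gamma(x)$ with $\|\Gamma\|_2\le1$. Put
\[
G=\E[\Gamma\mid y]\qquad\text{and}\qquad h=|G|.
\]
Then $\|h\|_2\le1$. If $R(y,z)$ has degree at most $t/2$, then $\E_\xi[R]$ is a function of $x$ of degree at most $t/2$. Therefore
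\begin{equation}\label{eq:model}
\E_D[\one_BR]=\E_D\bigl[\one_B\,\E_\xi[R]\bigr]=\E[\Gamma R]=\E[GR].
\end{equation}
The last step uses that $x$ and $z$ are independent given $y$. Taking $R=P^2$ proves item~1.

For item~2, write $P=P_A$ and let $\sigma(y)\in\{-1,1\}$ be the sign of $G(y)$. Then
\[
\E[hP^4]=\E[G\sigma^{\le k}P^4]+\E[G\sigma^{>k}P^4].
\]
We bound the two terms separately.

For fixed $x$, the function $P(z)$ is a polynomial of degree at most $d$ in the independent $p$-biased bits $[\xi_i\le p]$. So for $x\in B$, Fact~\ref{fact:hyper} gives $\E_\xi[P^8]^{1/8}\le\Lambda^d\gamma^{38}=\gamma^{37}$. The function $\sigma^{\le k}P^4$ has degree at most $k+4d\le t/2$. By~\eqref{eq:model}, Cauchy--Schwarz and~\eqref{eq:moments},
\[
\E[G\sigma^{\le k}P^4]=\E_D[\one_B\sigma^{\le k}P^4]
\le\E_D[(\sigma^{\le k})^2]^{1/2}\,\E_D[\one_BP^8]^{1/2}
\le\|\sigma^{\le k}\|_2\,\gamma^{148}\le\gamma^{148}.
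\]

For the second term, note that $G^{\le k-4d}P^4$ has degree at most $k$, so it is orthogonal to $\sigma^{>k}$. By H\"older's inequality, Lemma~\ref{lem:decay}(2) and Fact~\ref{fact:proj},
\begin{align*}
\E[G\sigma^{>k}P^4]=\E[G^{>k-4d}\,\sigma^{>k}P^4]
&\le\|G^{>k-4d}\|_2\,\|\sigma^{>k}\|_4\,\|P\|_{16}^4\\
&\le(2K)^{-(k-4d)}K^kK^{4d}=2^{-k}(2K^2)^{4d}\le\gamma^{148}.
\end{align*}
The last inequality is the choice of $L_0$.

Thus $\E[hP^4]\le2\gamma^{148}$. By Minkowski's inequality, Cauchy--Schwarz and~\eqref{eq:trunc},
\[
\E[hF_A^4]^{1/4}\le\E[hP^4]^{1/4}+\E[h(F_A-P)^4]^{1/4}\le2\gamma^{37}+\|F_A-P\|_8\le2\gamma^{37}+\gamma^{40}\le\gamma^{36}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:gain}]
Let $h_1(z)=\E[h\mid z]$ and $h_0(a)=\E[h\mid a]$. We repeatedly use that $a$ and $y$ are independent given $z$. By this and H\"older's inequality,
\[
\E[\one_A(a)h_0(a)]=\E[hF_A]\le\E[hF_A^4]^{1/4}\,\E[h]^{3/4}\le\tau .
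\]
Let $A'=\{a\in A:h_0(a)\le\tau^{4/5}\}$. Markov's inequality gives $U_q(A\setminus A')\le\tau^{1/5}$.

Write $F=F_{A'}$, so that $0\le F\le F_A$, and put
\[
Z=\E[\one_{A'}(a)h(y)]=\E[hF].
\]
We will show that $Z\le\tau^{4/3}$. This proves the claim, since H\"older's inequality then gives
\[
\E[hF^2]\le\E[hF]^{2/3}\,\E[hF^4]^{1/3}\le\tau^{8/9}\tau^{4/3}=\tau^{20/9}.
\]

We may assume $Z>0$. Let $\pi$ be the distribution of $(a,z,y)$ with density $\one_{A'}(a)h(y)/Z$ relative to the original one. The functions $h$, $h_1$, $h_0$ and $F$ are positive on its support. Under $\pi$, the marginal of $z$ has density $Fh_1/Z$. Its relative entropy is nonnegative, so
\begin{equation}\label{eq:e1}
\log Z\le\E_\pi\log F+\E_\pi\log h_1 .
\end{equation}
For the first term, Jensen's inequality gives
\begin{equation}\label{eq:e2}
\E_\pi\log F\le\frac13\log\E_\pi[F^3]=\frac13\log\frac{\E[hF^4]}{Z}\le\frac43\log\tau-\frac13\log Z .
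\end{equation}

For the second term, condition on a value of $a$ in the support of $\pi$. In the original distribution, the coordinates of $y$ are independent given $a$. Relative to the original conditional distributions given $a$, the word $y$ has density $h(y)/h_0(a)$ under $\pi$, and the word $z$ has density $h_1(z)/h_0(a)$.

The density of $\pi$ does not involve $z$. So in both distributions, $z$ is generated from $(a,y)$ by the same rule: choose a set $J$ that contains each coordinate independently with probability
\[
\lambda=\frac{p-q}{r-q}\le\frac pr=\frac16,
\]
and let $z$ agree with $y$ on $J$ and with $a$ elsewhere. With $a$ fixed, $z$ is a function of $(J,y_J)$. Applying a function cannot increase relative entropy, so Fact~\ref{fact:shearer} gives
\[
\E_\pi\Bigl[\log\frac{h_1(z)}{h_0(a)}\Bigm| a\Bigr]\le\frac16\,\E_\pi\Bigl[\log\frac{h(y)}{h_0(a)}\Bigm| a\Bigr].
\]
Now average over $a$. We have $h_0\le\tau^{4/5}$ on $A'$. Also $\E_\pi\log h\le\log\E_\pi[h]\le\log(\E[h^2]/Z)\le-\log Z$. Hence
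\begin{equation}\label{eq:e3}
\E_\pi\log h_1\le\frac56\,\E_\pi\log h_0+\frac16\,\E_\pi\log h\le\frac23\log\tau-\frac16\log Z .
\end{equation}
Substituting~\eqref{eq:e2} and~\eqref{eq:e3} into~\eqref{eq:e1} gives $\frac32\log Z\le2\log\tau$, that is, $Z\le\tau^{4/3}$.
\end{proof}

\section{Strongly exponential separation}\label{sec:rank}

In this section we prove Theorem~\ref{thm:main}. From now on, $q$ and $L$ are the constants of Theorem~\ref{thm:criterion}, and the other parameters of Section~\ref{sec:criterion} are no longer in use. Recall that a uniformly random word of a linear code is $t$-wise uniform if and only if the dual code has distance greater than $t$.

\subsection{The non-monotone upper bound}

The upper bound is the one in~\cite{CFMSY25}.

\begin{lemma}\label{lem:nc2}
Given $M\in\F_2^{k\times n}$ with $k\le n$, one can construct in polynomial time a Boolean circuit of depth $O(\log^2n)$ for $f_M$.
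\end{lemma}

\begin{proof}
Multiply each column by its input bit and test whether the rank is $k$. Rank over $\F_2$ is computable in $\NC^2$~\cite{Mul87}.
\end{proof}

\subsection{Monotone lower bounds from distance and dual distance}

\begin{theorem}\label{thm:code}
Let $M\in\F_2^{k\times m}$ have rank $k\ge1$, and let $\Code$ be its row space. Suppose that $\Code$ has distance at least $2(k+1)/q$ and dual distance greater than $t$, where $t\ge L$. Then every monotone circuit for $f_M$ has size at least $2^{t/L}$.
\end{theorem}

\begin{proof}
Take $\Sigma=\F_2$, and let $D$ be uniform on $\Code$. In a monotone circuit for $f_M$, replace the $i$-th variable by the test $[w_i=0]$. Call the resulting circuit $\Phi$.

If $x=u^{\mathsf T}M$ with $u\ne0$, then all columns with $x_i=0$ are orthogonal to $u$, so $\Phi(x)=0$. Hence $\Phi$ rejects $D$ with probability at least $1-2^{-k}\ge1/2$.

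For $a\sim U_q$, each column is selected independently with probability $q/2$. The selected columns fail to span $\F_2^k$ only if they avoid the support of some nonzero codeword. By a union bound, this has probability at most
\[
2^k(1-q/2)^{2(k+1)/q}\le2^ke^{-(k+1)}\le1/2 .
\]
So Theorem~\ref{thm:criterion} applies to $\Phi$.
\end{proof}

\subsection{An explicit code}

The construction in~\cite{CFMSY25} writes a Reed--Solomon code in binary, which loses logarithmic factors. We write an algebraic geometry code over a field of constant size in binary instead.

\begin{fact}[Garcia and Stichtenoth~\cite{GS96}; Shum et al.~\cite{SAKSD01}]\label{fact:ag}
Fix a prime power $\ell$. For every $j\ge1$ there is a function field over $\F_{\ell^2}$ of genus at most $\ell^j$ with more than $(\ell-1)\ell^j$ rational places. For $0\le s<(\ell-1)\ell^j$, a generator matrix of its one-point code of degree $s$ and length $(\ell-1)\ell^j$ can be computed in time $\mathrm{poly}(\ell^j)$.
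\end{fact}

By the Goppa bounds~\cite[Section~2.2]{Sti09}, this code has dimension at most $s+1$, distance at least $(\ell-1)\ell^j-s$, and dual distance at least $s-2\ell^j+2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a constant $b$ such that $\ell=2^b$ satisfies $\ell-4\ge18b/q$. Let $t=\ell^j$ be the largest power of $\ell$ with $2b(\ell-1)t\le n$. Then $t=\Omega(n)$.

Take the code of Fact~\ref{fact:ag} with $s=3t$. It has dimension at most $4t$, distance at least $(\ell-4)t$ and dual distance greater than $t$. Replace every symbol by its $2b$ coordinates in a fixed basis of $\F_{\ell^2}$ over $\F_2$. We get a binary linear code $\Code$ of length $m=2b(\ell-1)t\le n$ and dimension $k\le8bt$. Its distance is at least
\[
(\ell-4)t\ge18bt/q\ge2(k+1)/q .
\]
Any $t$ bits of a random codeword lie in at most $t$ symbols, and these symbols are independent and uniform. So $\Code$ has dual distance greater than $t$.

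Let $M$ be a full-rank generator matrix of $\Code$. By Theorem~\ref{thm:code}, $f_M$ needs monotone circuits of size $2^{t/L}=2^{\Omega(n)}$. Appending $n-m$ zero columns only adds irrelevant variables. The upper bound is Lemma~\ref{lem:nc2}.
\end{proof}

\begin{corollary}\label{cor:matroid}
Let $\mathcal B$ be the family of bases among the columns of the matrix in Theorem~\ref{thm:main}. Each of the following has size $2^{\Omega(n)}$:
\begin{enumerate}
\item every monotone arithmetic circuit that computes a positive power of $\sum_{S\in\mathcal B}\prod_{i\in S}X_i$;
\item every $(\min,+)$ circuit with nonnegative constants that approximates $\min_{S\in\mathcal B}\sum_{i\in S}X_i$ within a finite factor on all nonnegative weights.
\end{enumerate}
\end{corollary}

\begin{proof}
These are the reductions used in~\cite{CFMSY25,JS20}. For item~1, evaluate on Boolean inputs and record at each gate whether its value is positive. For item~2, give the selected columns weight $0$ and the others weight $1$, and record at each gate whether its value is $0$. In both cases the gates become $\vee$ and $\wedge$ gates, and the output is $f_M$.
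\end{proof}

\section{Constant-depth separation}\label{sec:tc}

We now prove Theorem~\ref{thm:tc}. Here we use that the constants in Theorem~\ref{thm:criterion} do not depend on the alphabet.

Let $Q$ be a prime, and write the elements of $\F_Q$ in binary with $\ell=\lceil\log_2Q\rceil$ bits. Take $2m\ell$ Boolean variables $X_{i,j,b}$, where $i\in[m]$, $j\in[\ell]$ and $b\in\{0,1\}$. A pair $(i,v)\in[m]\times\F_Q$ is \emph{present} if $X_{i,j,v[j]}=1$ for all $j\in[\ell]$, where $v[j]$ is the $j$-th bit of $v$.

For a linear code $\Code\subseteq\F_Q^m$, the function $g_\Code$ accepts if there is no codeword $c\in\Code$ with $c_i=v$ for all present pairs $(i,v)$. This function is monotone. Like the XOR-SAT function of~\cite{GKRS19}, it says that a system of linear equations has no solution.

\subsection{The non-monotone upper bound}

\begin{lemma}\label{lem:tc-upper}
Let $t<m<Q\le2m$, and let $\Code$ be the Reed--Solomon code of polynomials of degree less than $t$, evaluated at $1,\dots,m\in\F_Q$. Then $g_\Code$ has uniform majority circuits of constant depth and size $\mathrm{poly}(m)$.
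\end{lemma}

\begin{proof}
Any function of an integer linear form in polynomially many bits, with polynomially bounded coefficients, has such circuits. Indeed, two threshold gates test each possible value of the form.

First compute which of the $mQ$ pairs are present. If two present pairs share a position, accept. Otherwise the present pairs are $(i,v_i)$ for $i$ in some set $S\subseteq[m]$. If $|S|\le t$, reject. Otherwise let $T$ consist of the $t$ smallest elements of $S$. Membership in $T$ is decided by counting. By Lagrange interpolation, we must reject exactly when
\[
v_i=\sum_{j\in T}v_j\prod_{s\in T\setminus\{j\}}\frac{i-s}{j-s}\qquad\text{for all }i\in S\setminus T .
\]
We compute the products with discrete logarithms, as in~\cite{BCH86}. Fix a generator $\zeta$ of $\F_Q^\times$. For distinct $i,j,s$, precompute $0\le e_{ijs}<Q$ with $(i-s)/(j-s)=\zeta^{e_{ijs}}$. The product for the pair $(i,j)$ is then a function of the linear form $\sum_{s\ne i,j}e_{ijs}[s\in T]$. Multiplying it by $v_j$ is a function of $O(\log m)$ bits. Finally, the sum over $j$ modulo $Q$ is a function of a linear form in the bits of the summands. All these steps run in parallel over $i$ and $j$, and all tables can be built in polynomial time.
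\end{proof}

\subsection{Monotone lower bounds from dual distance}

\begin{theorem}\label{thm:consistency}
Let $m$ be sufficiently large. Let $\Code\subseteq\F_Q^m$ have dimension $k\le qm/2$ and dual distance greater than $t$, where $t\ge L$. Then every monotone circuit for $g_\Code$ has size at least $2^{t/L}$.
\end{theorem}

\begin{proof}
Take $\Sigma=\F_Q$, and let $D$ be uniform on $\Code$. Replace $X_{i,j,b}$ by the test that $w_i$ is a symbol whose $j$-th bit is $b$. Then $(i,v)$ is present if and only if $w_i=v$. So every codeword is rejected.

Let $a\sim U_q$, and let $S$ be its set of unerased positions. By Chebyshev's inequality, $|S|\ge k+2$ with probability at least $3/4$. Given such an $S$, the word $a_S$ is uniform, so it extends to a codeword with probability at most $Q^{k-|S|}\le1/4$. Hence $a$ is accepted with probability at least $9/16$, and Theorem~\ref{thm:criterion} applies.
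\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
Let $m$ be the largest integer with $2m\lceil\log_2(2m)\rceil\le n$, so that $m=\Theta(n/\log n)$. Choose a prime $Q$ with $m<Q\le2m$. Let $\Code$ be the Reed--Solomon code of dimension $t=\lfloor qm/2\rfloor$, whose dual distance is $t+1$. Let $g$ be $g_\Code$, padded with irrelevant variables. Lemma~\ref{lem:tc-upper} gives the upper bound, and Theorem~\ref{thm:consistency} gives the lower bound $2^{t/L}=2^{\Omega(n/\log n)}$.
\end{proof}

\begin{remark}[A full-rank function in constant depth]\label{rem:rank}
With the same $m$, $Q$ and $t$, let $M$ be the matrix over $\F_Q$ with a column $(1,i,\dots,i^{t-1},v)$ for each pair $(i,v)$. A set of columns spans $\F_Q^{t+1}$ if and only if it involves at least $t$ positions $i$ and no polynomial of degree less than $t$ passes through all its pairs. So the proof of Lemma~\ref{lem:tc-upper} puts $f_M$ in $\TC^0$. The proof of Theorem~\ref{thm:consistency}, with the tests $[w_i=v]$, gives the lower bound $2^{\Omega(m)}$. This is $2^{\Omega(\sqrt n)}$ in terms of the number $n=mQ$ of variables.
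\end{remark}

\begin{remark}[Tightness]\label{rem:tight}
The function $g$ has monotone circuits of size $2^m\mathrm{poly}(m)=2^{O(n/\log n)}$. It accepts if and only if two present pairs share a position, or some $t+1$ present pairs at distinct positions violate the linear relation that the code imposes on these positions. For each of the at most $2^m$ sets of positions, a monotone dynamic program over the partial sums in $\F_Q$ detects a violation.
\end{remark}

\begin{remark}[Avoiding algebraic geometry]
Theorem~\ref{thm:consistency} makes no assumption on the distance of $\Code$. Justesen's binary codes~\cite{Jus72} have linear distance at every fixed rate below $1$. Let $\Code$ be the dual of such a code of rate at least $1-q/2$. Then $g_\Code$ has $2m$ variables, lies in $\NC^2$, and needs monotone circuits of size $2^{\Omega(m)}$. So algebraic geometry codes are used only to make the hard function a full-rank function.
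\end{remark}

\end{document}
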